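# A Weyl law for Connes' quantized differential on limit sets, Julia sets and SLE curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the Riemann map onto a domain with fractal boundary of dimension $p>1$. We prove that the singular values of the Hankel operator $H_{\bar Z}$ satisfy a Weyl law $s_n\sim Cn^{-1/p}$ in three settings: geometrically finite Kleinian groups (cusps allowed), hyperbolic rational maps, and, almost surely, $\mathrm{SLE}_\kappa$ with $\kappa\le4$. On average, the singular vectors equidistribute to Hausdorff measure in the first two settings and to the natural parametrization in the third. In particular, the constant in the Connes–Sullivan trace formula is positive and independent of the trace. The main tool is a locality theorem for the spectrum of an arbitrary Hankel operator of weak Schatten class $\mathcal S^{p,\infty}$, $1<p<\infty$.

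## 1. Introduction

Let $P$ be the Szegő projection of $L^2(\mathbb T)$ onto $H^2$. For $f\in H^2$, the Hankel operator and the quantized differential are
$$H_{\bar f}=(1-P)\bar fP,\qquad df=[2P-1,f]=2H_{\bar f}^*.$$
When $df$ is compact, let $s_1\ge s_2\ge\dots$ be the nonzero eigenvalues of $|df|$, with orthonormal eigenvectors $\psi_n$.

### Previous results

Peller's theorems [Pe] determine the size of the sequence $(s_n)$ up to constants. Engliš and Zhang [EZ] estimated the Dixmier trace of $|H_{\bar f}|$ up to constants, showed that it can depend on the choice of trace, and asked about its relation to Hausdorff measure. Goffeng and Usachev [GU] extended the estimates and the counterexamples to $|H_{\bar f}|^p$, with exact formulas for $p=2,4,6$. Power asymptotics are known for symbols with finitely many singularities, by work of Pushnitski and Yafaev [PY].

Behind these questions lies the Connes–Sullivan formula [C, §IV.3]:
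$$\varphi\big(h(Z)|dZ|^p\big)=c(\varphi)\int h\,d\mathcal H^p .$$
Here $\varphi$ is a continuous trace on $\mathcal S^{1,\infty}$, and $\mathcal H^p$ is Hausdorff measure on the boundary. Connes, Sukochev and Zanin [CSZ] gave the complete proof for quasi-Fuchsian groups without parabolic elements. With McDonald [CMSZ], they proved it for quadratic Julia sets from the main cardioid. In both theorems the constant may depend on $\varphi$, and its positivity is proved for Dixmier traces with an additional invariance. To my knowledge, neither independence of $\varphi$ nor an asymptotic formula for $s_n$ was known for any of these fractals.

### New results

**Theorem 1 (Weyl law).** Let $Z:\mathbb D\to\Omega$ be a Riemann map onto a bounded simply connected domain of one of the following types.

- **(K)** $\Omega$ is an invariant component of the domain of discontinuity of a geometrically finite Kleinian group, $p=\dim_H\partial\Omega>1$, and $\mu=\mathcal H^p|_{\partial\Omega}$.
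- **(R)** $\Omega$ is a periodic Fatou component of a hyperbolic rational map, and is either a Jordan domain or completely invariant. Again $p=\dim_H\partial\Omega>1$ and $\mu=\mathcal H^p|_{\partial\Omega}$.
- **(S)** $\Omega$ is the left component of $\mathbb D\setminus\gamma$, where $\gamma$ is chordal $\mathrm{SLE}_\kappa$ from $-i$ to $i$ and $0<\kappa\le4$. Here $p=1+\kappa/8$, and $\mu$ is the $p$-dimensional Minkowski content measure (natural parametrization) of $\gamma$.

Then there is $c\in(0,\infty)$ such that the eigenvalues and eigenvectors of $|dZ|$ satisfy, for every continuous $h$,
$$\lim_{s\to0}\ s^p\sum_{s_n>s}\langle h(Z)\psi_n,\psi_n\rangle=c\int h\,d\mu.\tag{1}$$
In case (S) this holds almost surely, and $c$ is a deterministic constant depending only on $\kappa$.

Case (K) covers all finitely generated quasi-Fuchsian groups whose limit curve is not a circle. The exterior Riemann map of a hyperbolic polynomial, used in [CMSZ], is treated at the end of §5.

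**Corollary 2.** In each of these cases:

(a) $s_n\sim\big(c\,\mu(\partial\Omega)/n\big)^{1/p}$.

(b) $\varphi(h(Z)|dZ|^p)=c\int h\,d\mu$ for every continuous normalized trace $\varphi$ on $\mathcal S^{1,\infty}$, in particular for every Dixmier trace.

(c) If $\mathcal R_n$ denotes the rational functions of degree at most $n$ with no poles in $\overline{\mathbb D}$, then
$$\operatorname{dist}_{L^\infty(\mathbb T)}\big(Z,\mathcal R_n+\overline{H^\infty}\big)\sim\tfrac12\big(c\,\mu(\partial\Omega)/n\big)^{1/p}.$$

These results rest on a theorem about arbitrary symbols. For $f$ holomorphic in $\mathbb D$, put
$$d\lambda=\frac{dA(z)}{\pi(1-|z|^2)^2},\qquad f_z(u)=f\Big(\frac{u+z}{1+\bar zu}\Big)-f(z),\qquad b(z)=f_z'(0)=(1-|z|^2)f'(z).$$
For $1<p<\infty$, membership of $H_{\bar f}$ in $\mathcal S^{p,\infty}$ is equivalent to the existence of $K>0$ with
$$\lambda\{|b|>s\}\le Ks^{-p}\quad\text{for all }s>0.\tag{2}$$

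An *observable* is a bounded function $U$ of holomorphic maps $g:\mathbb D\to\mathbb C$ with $g(0)=0$, having three properties:

- it is continuous under locally uniform convergence;
- it is invariant under rotations of the source and of the target;
- for some $R$, it vanishes unless $1/R\le|g'(0)|\le R$.

**Theorem 3 (locality).** Let $1<p<\infty$, $\chi\in C_c^\infty(0,\infty)$ and $\varepsilon>0$. There is an observable $U=U_{p,\chi,\varepsilon}$ such that, for every $f$ satisfying (2) and every $a\in C(\overline{\mathbb D})$,
$$\limsup_{s\to0}\ s^p\Big|\operatorname{Tr}\big(a\,\chi(|df|/s)\big)-\int_{\mathbb D}a(z)\,U(f_z/s)\,d\lambda(z)\Big|\le\varepsilon K\|a\|_\infty .$$

Thus the asymptotic spectrum depends only on the statistics of the blow-ups $f_z/s$. This is analogous to the continuity of spectral measures under Benjamini–Schramm convergence of graphs. It also gives an exact limit formula for the Dixmier trace of $|df|^p$; see (6). To deduce Theorem 1, we prove that the blow-up statistics converge in each case.

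The constant $c$ is obtained as a limit, not in closed form. The endpoint $p=1$ of [EZ] is not treated.

## 2. Proof of the locality theorem

Write $\|T\|_r$ for Schatten norms and $N(t;T)$ for the number of singular values above $t$. Consider the unit vectors
$$k_z(\zeta)=\frac{\sqrt{1-|z|^2}}{1-\bar z\zeta}\in H^2,\qquad \ell_z(\zeta)=\bar\zeta\,\overline{k_z(\zeta)}\in(H^2)^\perp .$$

**Lemma 4.** Let $(e_z)$ be either of these families, and put $S(\beta)=\int\beta(z)\langle\cdot,k_z\rangle e_z\,d\lambda$.

(a) For compact $T$, we have $\lambda\{z:|\langle Tk_z,e_z\rangle|>2t\}\le Ct^{-1}\sum_j(s_j(T)-t)_+$.

(b) We have $\|S(\beta)\|_1\le\|\beta\|_{L^1(\lambda)}$, and $\|S(\beta)\|_r\le Cr\|\beta\|_{L^r(\lambda)}$ for $2\le r<\infty$.

*Proof.* Put $t_j=(s_j(T)-t)_+$. The singular value decomposition gives
$$|\langle Tk_z,e_z\rangle|\le t+(1-|z|^2)\sum t_j|u_j(z)v_j(z)|,$$
with $u_j,v_j$ in the unit ball of $H^2$. By the radial maximal theorem, the sum is at most $M(z/|z|)$, where $\|M\|_{L^1(\mathbb T)}\le C\sum t_j$. Radial integration gives $\lambda\{(1-|z|^2)M>t\}\le\|M\|_{L^1}/t$. This proves (a).

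Integrating (a) against $t^{r'-1}dt$ shows that $T\mapsto\langle Tk_z,e_z\rangle$ maps $\mathcal S^{r'}$ to $L^{r'}(\lambda)$ with norm at most $C/(r'-1)$, for $1<r'\le2$. Duality gives the second bound in (b). The first is immediate. ∎

Unless stated otherwise, take $e_z=\ell_z$. Condition (2) implies
$$\int_{|b|>t}|b|\,d\lambda\le C_pKt^{1-p},\qquad \int_{|b|\le t}|b|^{2p}\,d\lambda\le C_pKt^{p}.\tag{3}$$
For polynomials $u,v$, comparison of Taylor coefficients gives $\langle H_{\bar f}u,\bar\zeta\bar v\rangle=\pi^{-1}\int_{\mathbb D}\overline{f'}\,uv\,dA$. Hence
$$H_{\bar f}=S(\bar b),\qquad \langle H_{\bar f}k_z,\ell_z\rangle=\overline{b(z)},\qquad N(t;H_{\bar f})\le C_pKt^{-p}.\tag{4}$$
The middle identity is Cauchy's formula, and the last bound follows from (3) and Lemma 4(b).

Assume $\|a\|_\infty\le1$, and put $n=Ks^{-p}$ and $A=H_{\bar f}/s$. After rescaling $\chi$, we must approximate $\operatorname{Tr}(a\chi(|A^*|))$ to within $\varepsilon n+o(n)$. All choices below are independent of $f,a,K,s$.

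**Step 1: restriction to one range of scales.** Take a continuous $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[1/R,R]$ and to $0$ outside $(1/(2R),2R)$. Set
$$q=\vartheta(|b|/s),\qquad \beta=q\bar b/s,\qquad E=\{q\ne0\},\qquad A_1=S(q^2\beta).$$
Then $|\beta|\le2R$ and $\lambda(E)\le(2R)^pn$. By (3) and Lemma 4, we can write $A-A_1=T_1+T_2$ with
$$\|T_1\|_1\le CR^{1-p}n,\qquad \|T_2\|_{2p}^{2p}\le CR^{-p}n.$$
Given $\eta>0$, we can therefore fix $R$ so that $A-A_1=X+Y$, with $\|X\|\le\eta$ and $\operatorname{rank}Y\le\eta n$.

Extend $\chi$ evenly. If $\mathcal C(T)$ is the Cayley transform of $\begin{pmatrix}0&T\\T^*&0\end{pmatrix}$, then
$$\chi(|T^*|)\oplus\chi(|T|)=\sum_{j\in\mathbb Z} c_j\,\mathcal C(T)^j,\qquad \sum|jc_j|<\infty.$$
The resolvent identity now yields
$$\big\|\chi(|T^*|)-\chi(|T'^*|)\big\|\le C_\chi\|T-T'\|,\qquad \big\|\chi(|T^*|)-\chi(|T'^*|)\big\|_1\le C_\chi\operatorname{rank}(T-T').\tag{5}$$
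For small $\eta$, both $\chi(|A^*|)$ and $\chi(|(A-X)^*|)$ have rank at most $C_{\chi,p}n$, by (4). Thus
$$\|\chi(|A^*|)-\chi(|A_1^*|)\|_1\le C_{\chi,p}\,\eta n.$$
It suffices to treat $A_1$, with $R$ fixed.

**Step 2: reduction to moments.** Lemma 4 gives $\|A_1\|_r^r\le(C_Rr)^rn$ for $r\ge2$. Hence, for some $\delta=\delta(R,p)>0$,
$$\operatorname{Tr}\big(|A_1|^2e^{\delta|A_1|}\big)\le C_Rn.$$
The even function $\chi(t)/t^2$ can be approximated by even polynomials in the norm $\sup_t e^{-\delta|t|}|\cdot|$. This classical fact follows by duality, since a measure with an exponential moment is determined by its moments. It therefore suffices to approximate $\operatorname{Tr}(a(A_1A_1^*)^k)$ for each fixed $k\ge1$.

**Step 3: transfer to the disc.** Define $V,W:L^2(\lambda)\to L^2(\mathbb T)$ by
$$Vu=\int uq\,k_z\,d\lambda,\qquad Wu=\int uq\,\ell_z\,d\lambda.$$
Then $A_1=W\beta V^*$. The operator $\Gamma=V^*V$ has kernel $q(z)q(w)\langle k_w,k_z\rangle$, and $\Gamma'=W^*W$ has the conjugate kernel. Lemma 4 with $e_z=k_z$, applied to $VV^*$, gives
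$$\|\Gamma\|_r^r=\|\Gamma'\|_r^r\le C_{r,R}\,n\qquad(r\ge2).$$

Let $a$ act by multiplication on both spaces. Since $\|(a-a(z))\ell_z\|\to0$ as $|z|\to1$,
$$\|aW-Wa\|_2^2=\int q^2\,\|(a-a(z))\ell_z\|^2\,d\lambda=o(n).$$
Hölder's inequality gives $\|\beta V^*A_1^*(A_1A_1^*)^{k-1}\|_2=O(n^{1/2})$. Therefore
$$\operatorname{Tr}\big(a(A_1A_1^*)^k\big)=\operatorname{Tr}\big(a(\beta\Gamma\bar\beta\Gamma')^k\big)+o(n).$$

**Step 4: removal of distant interactions.** The standard Forelli–Rudin estimate gives
$$\int|\langle k_z,k_w\rangle|^{3/2}(1-|w|^2)^{1/2}\,d\lambda(w)\le C(1-|z|^2)^{1/2}.$$
By Schur's test, the kernel $|\langle k_z,k_w\rangle|^{3/2}$ defines a bounded operator on $L^2(\lambda)$.

Let $\Gamma_\eta$ be obtained by restricting the kernel of $\Gamma$ to $|\langle k_z,k_w\rangle|>\eta$. This condition bounds the hyperbolic distance from $z$ to $w$. We get
$$\|\Gamma-\Gamma_\eta\|_2^2\le\eta^{1/2}\iint_{E\times E}|\langle k_z,k_w\rangle|^{3/2}\,d\lambda\,d\lambda\le C\eta^{1/2}\lambda(E).$$
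Also $\|\Gamma_\eta\|\le C_\eta$ and $\|\Gamma_\eta\|_2\le\|\Gamma\|_2$. Hence $\|\Gamma_\eta\|_r^r\le C_{\eta,r,R}\,n$ for $r\ge2$. The same holds for $\Gamma'$.

Replace the $2k$ factors $\Gamma,\Gamma'$ by truncations, one at a time. Choose the $j$-th parameter $\eta_j$ after $\eta_1,\dots,\eta_{j-1}$. Apply Hölder's inequality with exponent $2$ on the difference and $2(2k-1)$ on the other factors. Each replacement then costs an arbitrarily small multiple of $n$.

**Step 5: the observable.** The truncated trace equals $\int a(z_1)\,J(f/s;z_1,\dots,z_{2k})\prod d\lambda(z_j)$. With cyclic indices and $b_g=(1-|z|^2)g'$,
$$J(g;z)=\prod_{j=1}^{2k}\vartheta(|b_g(z_j)|)^3\,\mathbf 1\{|\langle k_{z_j},k_{z_{j+1}}\rangle|>\eta_j\}\prod_{j\text{ odd}}\overline{b_g(z_j)}\,b_g(z_{j+1})\,\langle k_{z_{j+1}},k_{z_j}\rangle\langle k_{z_{j+1}},k_{z_{j+2}}\rangle .$$
A disc automorphism $\phi$ satisfies
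$$1-\phi(z)\overline{\phi(w)}=(1-z\bar w)\,\phi'(z)^{1/2}\,\overline{\phi'(w)^{1/2}}.$$
The resulting phases cancel, so $J(g\circ\phi;z_1,\dots,z_{2k})=J(g;\phi z_1,\dots,\phi z_{2k})$. Define
$$U(g)=\int J(g;0,z_2,\dots,z_{2k})\,d\lambda(z_2)\cdots d\lambda(z_{2k}).$$
The integrand is bounded by $(2R)^{2k}$, is continuous in $g$, and has fixed compact support. Thus $U$ is an observable, and the truncated trace is $\int a(z)U(f_z/s)\,d\lambda$. The linear combination prescribed by Step 2 proves Theorem 3. ∎

## 3. From local statistics to spectral asymptotics

**Proposition 5.** Let $f$ satisfy (2), and let $0\le a\in C(\overline{\mathbb D})$. Suppose that
$$m_a(U)=\lim_{s\to0}s^p\int a(z)U(f_z/s)\,d\lambda$$
exists for every observable $U$. Then $s^p\sum_{s_n>s}\langle a\psi_n,\psi_n\rangle$ converges to a finite number $c(m_a)$. This number depends only on $p$ and the functional $m_a$, and is positively homogeneous in $m_a$. If $a=1$ and $m_1\ne0$, then $c(m_1)>0$.

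*Proof.* By Theorem 3, the limit $\Lambda(\chi)=\lim s^p\operatorname{Tr}(a\chi(|df|/s))$ exists and equals $\lim_{\varepsilon\to0}m_a(U_{p,\chi,\varepsilon})$. It is a positive functional, and $\Lambda(\chi(\cdot/t))=t^{-p}\Lambda(\chi)$. So it is integration against $c\,p\,t^{-p-1}dt$ for some $c\ge0$. The tail bound in (4) allows us to pass to $\chi=\mathbf 1_{(1,\infty)}$.

Suppose $a=1$ and $c=0$. Then $s^{-1}\int_s^\infty N(t;H_{\bar f})\,dt=o(s^{-p})$. Lemma 4(a) and (4) give $\lambda\{|b|>s\}=o(s^{-p})$, so $m_1=0$. ∎

**A formula for general symbols.** Without any convergence hypothesis, every $f$ satisfying (2) and every Dixmier trace obey
$$\operatorname{Tr}_\omega|df|^p=\lim_{j\to\infty}\ \omega\text{-}\!\lim_{n}\frac1{\log n}\int_{n^{-1/p}}^1\int_{\mathbb D}U_j(f_z/s)\,d\lambda(z)\,ps^{p-1}ds,\tag{6}$$
with observables $U_j$ depending only on $p$. To see this, fix $\chi$ with $\int_0^\infty\chi(1/s)\,ps^{p-1}ds=1$ and take $U_j=U_{p,\chi,1/j}$. By (4),
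$$\int_{n^{-1/p}}^1\operatorname{Tr}\chi(|df|/s)\,ps^{p-1}ds=\sum_{k\le n}s_k^p+O(1),$$
and Theorem 3 gives (6).

**Proof of Corollary 2 from Theorem 1.** Part (a) is (1) with $h=1$. Part (c) then follows from the Adamyan–Arov–Krein theorem [Pe, Ch. 4], which identifies the distance with $s_{n+1}/2$.

For (b), put $x_k=\langle h(Z)\psi_k,\psi_k\rangle$. By (1), the Cesàro means of $x_k$ tend to $\int h\,d\mu/\mu(\partial\Omega)$. With (a), this gives
$$\frac1{\log2}\sum_{2^j\le k<2^{j+1}}x_ks_k^p\longrightarrow c\int h\,d\mu.$$
Compress $h(Z)|dZ|^p$ to the closed span of the $\psi_k$, which does not change its traces. By [KLPS, Theorem 5.2], the partial sums of its eigenvalues differ from $\sum_{k\le n}x_ks_k^p$ by $O(1)$.

By [SSUZ], a continuous normalized trace is a bounded, normalized, shift-invariant functional applied to the dyadic block sums of the eigenvalues, divided by $\log2$. Such a functional extends the ordinary limit and annihilates the successive differences of a bounded sequence. This proves (b). ∎

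### Geometric formulation

For a simply connected domain $0\in D\subsetneq\mathbb C$, write $U(D)=U(g)$, where $g:\mathbb D\to D$ is conformal and $g(0)=0$. A *shape function* is a rotation-invariant, Carathéodory-continuous function of $D$ that vanishes unless the conformal radius at $0$ lies in some interval $[1/R,R]$. These domains form a compact metrizable space. Every observable restricts to a shape function.

Let $\rho(w)=\rho_\Omega(w)$ be the conformal radius of $\Omega$ at $w$. Under $w=Z(z)$, we have $|b(z)|=\rho(w)$ and $d\lambda=dA(w)/(\pi\rho(w)^2)$.

In all three cases $\partial\Omega$ is locally connected: see [AM] for (K) and [RS] for (S), while for (R) this is classical. Thus $Z$ is continuous on $\overline{\mathbb D}$. By Proposition 5, Theorem 1 reduces to two statements.

- **(H1)** $\lambda\{\rho>s\}=O(s^{-p})$.
- **(H2)** There is a functional $m$, nonzero on some observable, such that for all shape functions $U$ and all continuous $h$,
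$$I_s(U,h):=s^p\int_\Omega h(w)\,U\Big(\frac{\Omega-w}{s}\Big)\,d\lambda(w)\longrightarrow m(U)\int h\,d\mu .$$

In case (S), we must also show that $m$ is deterministic.

**Lemma 6.** Given a shape function $U$ and $\varepsilon>0$, there is $\eta>0$ with the following property. Let $D,D'\subsetneq\mathbb C$ be simply connected, and let $w\in D$ satisfy $\rho_D(w)\le\eta r$. Suppose $g$ is univalent on $B=B(w,r)$ and $g(B\cap D)=g(B)\cap D'$. Then, for all $s>0$,
$$\Big|\frac{\rho_{D'}(gw)}{|g'(w)|\rho_D(w)}-1\Big|\le\varepsilon,\qquad \Big|U\Big(\frac{D'-gw}s\Big)-U\Big(\frac{|g'(w)|(D-w)}s\Big)\Big|\le\varepsilon.$$

*Proof.* Normalize so that $w=gw=0$ and $g'(0)=\rho_D(0)=1$. Take a sequence of counterexamples with $r\to\infty$. By Koebe's theorems, $g$ and $g^{-1}$ tend to the identity locally uniformly in $\mathbb C$. Pass to a subsequence along which $D$ converges. The kernel theorem shows that $D'$ has the same limit. Only $s$ in a compact subset of $(0,\infty)$ matters, so continuity of $U$ gives a contradiction. ∎

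## 4. Kleinian groups

Passing to a subgroup of finite index, assume the group $G$ is torsion-free. Its limit set is $\partial\Omega$. The point $\infty$ lies in the domain of discontinuity and has trivial stabilizer.

Since $Z^{-1}GZ$ is Fuchsian, $G$ contains no copy of $\mathbb Z^2$. All cusps therefore have rank $1<p$. By Sullivan [Su], the critical exponent is $p$, the Bowen–Margulis–Sullivan measure is finite, and $\mu$ is a positive finite multiple of the Patterson–Sullivan measure for the Euclidean metric.

For $g\ne1$, write
$$g(\zeta)=u_g-\frac{q_g}{\zeta-v_g},\qquad r_g=|q_g|.$$
The points $u_g=g\infty$ and $v_g=g^{-1}\infty$ are bounded and lie outside $\Omega$.

Let $o=(0,1)\in\mathbb H^3$. Roblin's theorem [Ro, Théorème 4.1.1] states that
$$e^{-pT}\sum_{d(o,go)\le T}\delta_{go}\otimes\delta_{g^{-1}o}$$
converges weakly to a positive multiple of $\nu\otimes\nu$, where $d\nu=(1+|\xi|^2)^{-p}d\mu$. As $g\to\infty$, the points $go$ and $g^{-1}o$ are asymptotic to $u_g$ and $v_g$ in the compactification. Moreover, $2\cosh d(o,go)$ is the squared Hilbert–Schmidt norm of $g\in SL_2(\mathbb C)$, so
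$$r_g\sim e^{-d(o,go)}(1+|u_g|^2)(1+|v_g|^2).$$
Consequently $\#\{g:r_g>s\}\le Cs^{-p}$, and vaguely on $\mathbb C^2\times(0,\infty)$,
$$s^p\sum_{g\ne1}\delta_{(u_g,v_g,r_g/s)}\longrightarrow C_0\,\mu\otimes\mu\otimes t^{-p-1}dt,\qquad C_0>0.\tag{7}$$

**Lemma 7.** $\#\{g:\rho(gw)>s\}\le Cs^{-p}$, uniformly in $w\in\Omega$ and $s>0$.

*Proof.* For $w$ in a compact set, use $\rho(gw)=\rho(w)r_g/|w-v_g|^2\le Cr_g$.

By Ahlfors [Ah], $\Omega/G$ has finite hyperbolic area. It has a fundamental set consisting of a relatively compact part and finitely many cusp regions
$$A\{u:0\le\operatorname{Re}u<1,\ \operatorname{Im}u\ge1\}.$$
Here $A$ is Möbius, $A^{-1}GA$ contains $T(u)=u+1$, and $A^{-1}\Omega$ contains the upper half-plane. By geometric finiteness, the finite part of $A^{-1}\partial\Omega$ lies in a horizontal strip. So $\rho_{A^{-1}\Omega}(u)\le Cy$ when $y=\operatorname{Im}u\ge1$.

Write $|(gA)'(u)|=r/|u-v|^2$, where $v=(gA)^{-1}\infty$. We claim that $-C\le\operatorname{Im}v\le0$. The upper bound holds because $v\notin A^{-1}\Omega$. If the lower bound failed, $v$ and $v+1$ could be arbitrarily close in the hyperbolic metric of the domain of discontinuity. This contradicts discreteness of the orbit of $\infty$.

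Replacing $gA$ by $gAT^k$ preserves $r$ and shifts $v$ by $-k$. Each coset thus has a representative with $|\operatorname{Re}v|\le1$, for which $\rho(gAi)\asymp r$. By the compact case, at most $Ct^{-p}$ cosets have $r>t$.

The inequality $\rho(gAT^ku)>s$ forces $y^2\le|u+k-v|^2<Cry/s$. Hence $r>sy/C$, and at most $C(ry/s)^{1/2}$ values of $k$ qualify. The total count is at most
$$C(y/s)^{1/2}\sum_{\text{cosets}:\,r>sy/C}r^{1/2}\le Cy^{1-p}s^{-p}.\qquad∎$$

Integrating Lemma 7 over a fundamental set $F$ proves (H1). For (H2), put
$$\Omega_{w,v}=\Big\{\frac1{w-v}-\frac1{\zeta-v}:\zeta\in\Omega\Big\}.$$
This domain depends continuously on $v\notin\Omega$. Since $g\Omega=\Omega$, we have $\Omega-gw=q_g\Omega_{w,v_g}$. Thus
$$I_s(U,h)=\int_F s^p\sum_{g\ne1}h(gw)\,U\big((r_g/s)\,\Omega_{w,v_g}\big)\,d\lambda(w)+o(1).$$
For fixed $w$, we have $gw-u_g\to0$, so (7) gives the limit of the integrand. Lemma 7 permits dominated convergence. This proves (H2), with
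$$m(U)=C_0\int_F\int_{\partial\Omega}\int_0^\infty U(t\,\Omega_{w,v})\,t^{-p-1}dt\,d\mu(v)\,d\lambda(w).$$
This is positive when $U$ is a nonzero, nonnegative function of the conformal radius. Case (K) is proved.

## 5. Rational maps

Replace the rational map $\Phi$ by an iterate so that $\Phi(\Omega)=\Omega$, and put $J=\partial\Omega$. Conditions (H1) and (H2) do not depend on $Z$, so take $Z(0)$ to be the attracting fixed point. Then $Z^{-1}\Phi Z$ is a Blaschke product of degree at least two fixing $0$.

For $w$ near $J$, we have $\Phi(w)\in\Omega$ if and only if $w\in\Omega$. This is clear in the completely invariant case. In the Jordan case, it holds because $\Phi:\overline\Omega\to\overline\Omega$ is open and $\Phi$ is locally injective near $J$. Thus $J$ is a conformal expanding repeller. It is topologically exact, being a factor of the Blaschke product on $\mathbb T$.

For $x\in J$, let $\mathcal G_n(x)$ consist of the inverse branches $g$ of $\Phi^n$ at $x$ with $g(x)\in J$. Put $\mathcal G(x)=\bigsqcup_{n\ge0}\mathcal G_n(x)$. The following facts are standard for expanding repellers [PrU]. For some $r_0>0$:

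- these branches are univalent on $B=B(x,2r_0)$, and $g(B\cap\Omega)=g(B)\cap\Omega$;
- they enumerate the preimages in $\Omega$ of each $w\in B\cap\Omega$;
- $\mu$ is a finite nonzero conformal measure, and $\sum_{g\in\mathcal G_n(x)}|g'(x)|^p\asymp1$.

**Lemma 8.** The logarithms of the moduli of the multipliers of cycles in $J$ do not lie in a discrete subgroup $a\mathbb Z$.

*Proof.* We use a homoclinic argument of the kind in [ES]. Suppose they do. Choose a fixed point $x_0\in J$ with multiplier $\sigma$. Let $\Psi$ be its Poincaré function, so that $\Psi(\sigma\zeta)=\Phi(\Psi(\zeta))$, $\Psi(0)=x_0$ and $\Psi'(0)=1$. Use $\Psi$ as a coordinate on a small disc $\Delta$ about $0$, and put $X=\Delta\cap\Psi^{-1}J$.

Call a branch in $\mathcal G(x_0)$ a *return* if, in this coordinate, it maps $\Delta$ compactly into itself. Returns include $\zeta\mapsto\zeta/\sigma$ and are closed under composition. Their fixed points are periodic points in $J$. By exactness, their values at $0$ are dense in $X$.

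For a return $g$, consider the multiplier of $\zeta\mapsto g(\sigma^{-j}\zeta)$ and let $j\to\infty$. This gives $\log|g'(0)|\in a\mathbb Z$. Applying this to compositions $g\circ g_1$ gives $\log|g'|\in a\mathbb Z$ on $X$. Since $\dim_HX=p>1$, the set $X$ is not contained in countably many analytic curves. So $g'$ is constant.

Choose a return $g\in\mathcal G_n(x_0)$ with $g(0)\ne0$. Then $\Psi$ is invariant under $\sigma^ng(\zeta)=\alpha\zeta+\beta$, where $\beta\ne0$. By the functional equation, it is also invariant under $\alpha\zeta+\sigma\beta$. Hence it has period $(\sigma-1)\beta$.

By Ritt's theorem [Ri], a rational map with a periodic Poincaré function is conjugate to a power map, a Chebyshev polynomial up to sign, or a Lattès map. None of these has a Fatou component with boundary of dimension above one. ∎

Lemma 8 is the non-lattice hypothesis of Lalley's renewal theorem [La]; see also [PU, Theorem 1.1]. Apply that theorem to a Markov partition of $J$. For $x$ in the dense set $J_0$ of relative interior points of the partition, it gives the vague limit
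$$s^p\sum_{g\in\mathcal G(x)}\delta_{(g(x),\,|g'(x)|/s)}\longrightarrow C(x)\,\mu\otimes t^{-p-1}dt,\qquad C(x)\asymp1.\tag{8}$$
With bounded distortion, it also gives, for all $x\in J$ and $s>0$,
$$\#\{g\in\mathcal G(x):|g'(x)|>s\}\le Cs^{-p}.\tag{9}$$

Let $F_k$ be the set of points of $Z(\{|z|>1/2\})$ whose orbit first leaves this set at time $k+1$. These sets have positive area, are relatively compact in $\Omega$, and approach $J$ uniformly. They satisfy $F_{k+n}=\Omega\cap\Phi^{-n}F_k$.

For large $k$ and $w\in F_k$, choose measurably $x=x(w)\in J_0$ with $|x-w|\le2\operatorname{dist}(w,J)$. Lemma 6 and Koebe distortion give
$$\rho(gw)=(1+o_k(1))\,|g'(x)|\,\rho(w),\qquad |g'(w)|=(1+o_k(1))\,|g'(x)|,$$
where $o_k(1)\to0$ uniformly as $k\to\infty$. Change variables from one fixed $F_k$ to its preimages. The bound $\sum_{\mathcal G_n(x)}|g'(x)|^p\asymp1$ then gives $\int_{F_k}\rho^p\,d\lambda\asymp1$ uniformly in large $k$, and (9) gives (H1).

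For fixed $k$ and small $s$, the integrand of $I_s$ vanishes outside $\bigcup_{j\ge k}F_j$. The same change of variables and Lemma 6 give
$$I_s(U,h)=\int_{F_k}s^p\sum_{g\in\mathcal G(x)}h(g(x))\,U\big(|g'(x)|(\Omega-w)/s\big)\,d\lambda(w)+o_k(1).$$
Indeed, each summand changes by $o_k(1)$, and by (9) at most $C(\rho(w)/s)^p$ summands are involved.

By (8) and dominated convergence, the integral tends to $m_k(U)\int h\,d\mu$, where
$$m_k(U)=\int_{F_k}C(x(w))\int_0^\infty U(t(\Omega-w))\,t^{-p-1}dt\,d\lambda(w).$$
Taking $h=1$ shows that $m_k(U)$ is Cauchy. Its limit $m(U)$ satisfies (H2). For a nonzero, nonnegative function $U$ of the conformal radius, $m_k(U)\asymp\int_{F_k}\rho^p\,d\lambda\asymp1$, so $m(U)>0$. Case (R) is proved.

**The basin of infinity.** Formula (1) also holds when $Z$ maps $\mathbb D$ onto the basin of infinity of a hyperbolic polynomial with connected Julia set $J$ of dimension $p>1$, with $Z(0)=\infty$.

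Choose $w_0$ in a bounded Fatou component. Then $Y=1/(Z-w_0)$ falls under case (R). Let $f$ be $Z$ minus its principal part at $0$. As $|z|\to1$,
$$f_z=-Y(z)^{-2}Y_z+o(|Y_z'(0)|)+O(1-|z|)$$
locally uniformly. The last term is negligible, because $\lambda\{1-|z|>\varepsilon s\}=O_\varepsilon(1/s)=o(s^{-p})$. In particular, $f$ satisfies (2).

Now use (H2) for $Y$, a partition of unity, and the scaling relation $m(U(t\,\cdot))=t^pm(U)$. For a weight $a$ equal to $h(Z)$ near $\mathbb T$, they give
$$m_a(U)=m(U)\int_{Y(\mathbb T)}h(w_0+1/y)\,|y|^{-2p}\,d\mathcal H^p(y)=m(U)\int_Jh\,d\mathcal H^p.$$
Apply Proposition 5 to $f$. The difference $dZ-df$ has finite rank, so by (5) it does not affect the limit.

## 6. SLE

The curve $\gamma$ is simple and meets $\mathbb T$ only at its endpoints [RS]. By Lawler and Rezaei [LR, Theorem 1.1], almost surely
$$s^{p-2}\,\mathbf 1\{\operatorname{dist}(w,\gamma)<s\}\,dA(w)\longrightarrow\mu\quad\text{weakly},\tag{10}$$
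and $\mu$ is finite and nonzero. Here their statement is transported to $\mathbb D$ by a Möbius map, and reversibility [Zh] handles the terminal point.

For $w\in\mathbb D\setminus\gamma$, let $\Omega_w$ be the component containing $w$, and let $\rho(w)$ be its conformal radius at $w$. Put $E_s=\{\rho\le s\}$. By (10), there is a finite random $K$ with
$$\operatorname{Area}(E_s)\le Ks^{2-p}\quad\text{for all }s>0.\tag{11}$$
Dyadic summation proves (H1).

For a pair $U=(U^+,U^-)$ of real shape functions, define
$$J_s(U,h)=s^{p-2}\int_{\mathbb D}h(w)\,U^\pm\big((\Omega_w-w)/s\big)\,dA(w),$$
using $+$ on the left of $\gamma$ and $-$ on the right. We show that, almost surely, $J_s(U,h)$ converges to a deterministic multiple of $\int h\,d\mu$. Fix $R$ so that $U^\pm$ are supported on conformal radii in $[1/R,R]$.

### Step 1: the shape seen from one point

Let $D_t=\mathbb D\setminus\gamma[0,t]$, with conformal radius $\rho_t$ and Green function $G_t$. Let $Y_t:D_t\to\mathbb H$ be the centred Loewner map, so that $dY_t=2\,dt/Y_t-\sqrt\kappa\,dB_t$. Put $\theta_t=\arg Y_t$ and $P_t=-2\operatorname{Im}(1/Y_t)>0$. Itô's formula gives
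$$d\log\rho_t=-P_t^2\,dt,\qquad d\theta_t=\tfrac{\kappa-4}{4}\cot\theta_t\,P_t^2\,dt+\tfrac{\sqrt\kappa}2P_t\,dB_t,$$
$$dG_t(w,w')=-P_t(w)P_t(w')\,dt.\tag{12}$$
Identity (12) is Hadamard's formula, familiar from the coupling of SLE with the Gaussian free field [SS].

For $x\in[0,\pi]$ and a continuous path $\omega$ starting at $0$, solve
$$\Theta_u=x+\tfrac{\sqrt\kappa}2\,\omega_u+\tfrac{\kappa-4}4\int_0^u\cot\Theta_v\,dv\tag{13}$$
until the exit time $\tau$ from $(0,\pi)$. Let $\Delta_u\subset\mathbb D$ be the radial Loewner chain driven by $e^{i\xi_u}$, where
$$\xi_u=2\Theta_u-\int_0^u\cot\Theta_v\,dv.$$
Its conformal radius at $0$ is $e^{-u}$. Let $\Delta_\tau$ be its Carathéodory limit. For $L>\log R$, set
$$V_L(x,\omega)=U^\pm(e^L\Delta_\tau),$$
with $+$ for exit at $\pi$ and $-$ for exit at $0$. Put $V_L=0$ if $\tau=\infty$. This function vanishes unless $|\tau-L|\le\log R$, so it depends only on $\omega|_{[0,T]}$, where $T=L+\log R+1$.

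Suppose $\rho_0(w)>se^L$, and let $\sigma=\sigma_w$ be the first time at which $\rho_t(w)=se^L$. On $\{\sigma<\infty\}$, use the clock $u=\int_\sigma^tP_v(w)^2\,dv$. Then $\theta(w)$ solves (13), with $x=\theta_\sigma(w)$ and a Brownian motion $\omega^w$. The clock ends exactly at $\tau$, because $\theta_t(w)$ tends to $\pi$ or $0$ according as $w$ lies left or right of $\gamma$ [Sc].

Let $\psi:\mathbb D\to D_\sigma$ be conformal, with $\psi(0)=w$ and $\psi(1)=i$. Then $D_t=\psi(\Delta_u)$. Indeed, the angle $\zeta_u$ of the image of the target satisfies $\zeta_u'=\cot((\zeta_u-\xi_u)/2)$ and $\xi_u-\zeta_u=2\Theta_u$, which gives the stated driving function. Hence $\Omega_w=\psi(\Delta_\tau)$, and Lemma 6 gives
$$\big|U^\pm((\Omega_w-w)/s)-V_L(\theta_\sigma(w),\omega^w)\big|\le\varepsilon_L\,\mathbf 1_{E_{Rs}}(w),\tag{14}$$
with deterministic $\varepsilon_L\to0$ as $L\to\infty$. If $\sigma_w=\infty$, the point $w$ contributes nothing to $J_s$.

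### Step 2: the mean

Put $\alpha=8/\kappa-1$. For Brownian $\omega$, the function $\sin^\alpha x$ is an eigenfunction of the generator of (13), with eigenvalue $-(2-p)$. The associated Doob transform is the radial Bessel process with generator $\frac\kappa8\partial_x^2+\cot x\,\partial_x$.

Its invariant law is proportional to $\sin^{8/\kappa}y\,dy$. Its transition density relative to this law tends uniformly to $1$; this is standard, and follows from the Gegenbauer expansion (see also [LR, §4]). The killed process (13) therefore has transition density
$$C_\kappa\, e^{-(2-p)u}\sin^\alpha x\,\sin y\,(1+o(1))\qquad(u\to\infty),\tag{15}$$
uniformly in $x,y$.

Fix $L_0>\log R$ and let $L>L_0$. By Lemma 6, $V_L$ differs by at most $\varepsilon_{L_0}\mathbf 1\{\tau\ge L-\log R\}$ from $V_{L_0}$ evaluated on the process restarted at time $L-L_0$. The latter is taken to be zero if the process has already exited. The Markov property and (15) give, uniformly in $x$,
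$$e^{(2-p)L}\,\mathbb E_xV_L=\mathfrak m_{L_0}\sin^\alpha x+O(\varepsilon_{L_0})+o(1)\qquad(L\to\infty),$$
where $\mathfrak m_{L_0}=C_\kappa e^{(2-p)L_0}\int_0^\pi\mathbb E_yV_{L_0}\,\sin y\,dy$. Hence $\mathfrak m_{L_0}$ converges to a deterministic linear functional $\mathfrak m(U)$, and
$$e^{(2-p)L}\,\mathbb E_xV_L\longrightarrow\mathfrak m(U)\sin^\alpha x\quad\text{uniformly in }x.\tag{16}$$

Suppose $U^\pm\ge0$, and $U^+\ge1$ on domains of conformal radius in $[1,e]$. By symmetry, $\mathbb E_{\pi/2}V_L\ge\frac12\mathbb P_{\pi/2}(L-1\le\tau\le L)$. So (15) shows that $\mathfrak m(U)>0$ for such $U$.

### Step 3: a bounded stochastic integrand

**Lemma 9.** Given $L$ and $\delta>0$, there is a uniformly bounded predictable functional $H_u(x,\omega)$, measurable in $x$ and zero for $u>T$, such that for each $x$, almost surely
$$V_L(x,\omega)\le\sup_y\mathbb E_yV_L+\delta+\int_0^\tau H_u\,d\omega_u .$$

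*Proof.* We first show that, for each $x$ and Wiener-almost every $\omega$, the function $V_L$ is continuous at $(x,\omega)$ in the uniform topology. If $\tau\ge T$, it vanishes nearby.

Otherwise suppose, by symmetry, that the exit is at $0$. Almost surely there are times $u_1>\tau$, arbitrarily close to $\tau$, with $\omega_{u_1}<\omega_\tau$. Fix one, and then take $u_0<\tau$ sufficiently close to $\tau$ (take $u_0=0$ if $x=0$). For nearby data $(x',\omega')$, the solution $\Theta'$ is uniformly close to $\Theta$ up to time $u_0$.

Since $\kappa\le4$, the drift is nonpositive on $(0,\pi/2]$. Thus, as long as $\Theta'$ survives in $[u_0,u_1]$,
$$\Theta'_u\le\Theta'_{u_0}+\tfrac{\sqrt\kappa}2(\omega'_u-\omega'_{u_0})<\pi/2.$$
The middle expression is negative at $u_1$. So $\Theta'$ exits at $0$ between $u_0$ and $u_1$. Loewner maps depend continuously on the driving function up to time $u_0$, and are uniformly Lipschitz in time on compact subsets of $\mathbb D$. This proves the continuity.

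Now define the $n$-Lipschitz majorants
$$V^{(n)}(x,\omega)=\sup_{x',\omega'}\big(V_L(x',\omega')-n|x-x'|-n\|\omega-\omega'\|_{C[0,T]}\big).$$
They decrease to $V_L$ at its continuity points. The continuous functions $x\mapsto\mathbb EV^{(n)}(x,\cdot)$ therefore decrease to $\mathbb E_xV_L$. By compactness of $[0,\pi]$, some $n$ satisfies
$$\max_x\mathbb EV^{(n)}(x,\cdot)\le\sup_y\mathbb E_yV_L+\delta/2.$$

Round $x$ to a point $\hat x$ of a finite grid of mesh $\delta/(2n)$. Then $V_L(x,\omega)\le V^{(n)}(\hat x,\omega)+\delta/2$. By the Clark–Ocone formula, a functional that is $n$-Lipschitz in the supremum norm equals its mean plus $\int_0^TH_u\,d\omega_u$, with $|H|\le n$. Apply this to $V^{(n)}(\hat x,\cdot)$, and condition on the path up to $\tau\wedge T$, which determines $V_L$. ∎

### Step 4: concentration

We claim that
$$\mathfrak m(U)=0\quad\Longrightarrow\quad J_s(U,h)\to0\ \text{ almost surely}.\tag{17}$$
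Assume $0\le h\le1$ and fix $\varepsilon>0$. By (16), choose $L$ with $\varepsilon_L\le\varepsilon$ and $\sup_x\mathbb E_xV_L\le\varepsilon e^{-(2-p)L}$. Apply Lemma 9 with $\delta=\varepsilon e^{-(2-p)L}$.

In the original time, the stochastic integral for $w$ becomes $\int_0^\infty H_t(w)P_t(w)\,dB_t$. Here $|H_t(w)|\le n$, and $H_t(w)=0$ before $\sigma_w$. Points with $\rho_0(w)\le se^L$ have total area $O(s)$, and we put $H_t(w)=0$ for them. Integrating in $w$ and using (11) and (14), we obtain
$$J_s(U,h)\le O(s^{p-1})+\varepsilon K(R^{2-p}+2)+M_s,\tag{18}$$
where
$$M_s=s^{p-2}\int_0^\infty\Big(\int_{\mathbb D}h\,H_tP_t\,dA\Big)dB_t.$$
The stochastic Fubini theorem applies because $\int_0^\infty H_t(w)^2P_t(w)^2\,dt\le n^2T$ for every $w$.

We bound the total quadratic variation $Q_s$ of this martingale pathwise. With $E=E_{se^L}$, identity (12) gives
$$Q_s\le n^2s^{2p-4}\iint_{E\times E}G_{\sigma_w\vee\sigma_{w'}}(w,w')\,dA(w)\,dA(w').$$
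Koebe's growth theorem gives $|w-w'|\le\rho_t(w)/\big(4\sinh^2(G_t(w,w')/2)\big)$. Hence
$$G_t(w,w')\le\big(\rho_t(w)/|w-w'|\big)^{1/2}.$$
By rearrangement, $\iint_{E\times E}|w-w'|^{-1/2}\,dA\,dA\le C\operatorname{Area}(E)^{7/4}$. With (11), this yields
$$Q_s\le C_{n,L}\,K^{7/4}\,s^{\,2p-4+\frac12+\frac74(2-p)}=C_{n,L}\,K^{7/4}\,s^{p/4}.$$

The exponential martingale inequality gives
$$\mathbb P\big(M_s>s^{p/16},\ Q_s\le s^{3p/16}\big)\le\exp(-s^{-p/16}/2).$$
These probabilities are summable along $s=1/j$. Along this sequence, almost surely $Q_s\le s^{3p/16}$ eventually. By Borel–Cantelli, $\limsup_jM_{1/j}\le0$.

Let $\varepsilon\to0$ along a sequence in (18), and repeat the argument with $-U$. This gives $J_{1/j}(U,h)\to0$. Uniform continuity of $U$ and (11) extend the limit to all $s\to0$, proving (17).

### Step 5: identification of the limit

Choose $0\le\vartheta\in C_c(0,\infty)$ with $\vartheta\ge1$ on $[1/4,e]$, and put $U_0^\pm(D)=\vartheta(\operatorname{dist}(0,\partial D))$. By Step 2 and Koebe's quarter theorem, $\mathfrak m(U_0)>0$. By (10),
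$$J_s(U_0,h)\to c_0\int h\,d\mu,\qquad c_0=(2-p)\int_0^\infty\vartheta(t)\,t^{1-p}\,dt>0.$$
Apply (17) to $U-\frac{\mathfrak m(U)}{\mathfrak m(U_0)}U_0$. Almost surely,
$$J_s(U,h)\longrightarrow c_0\,\frac{\mathfrak m(U)}{\mathfrak m(U_0)}\int h\,d\mu .$$
By separability and (11), this holds simultaneously for all $U$ and $h$.

Finally, for a single shape function $U$, the quantity $I_s(U,h)$ equals $J_s$ for the pair $\big(U(D)/(\pi\rho_D(0)^2),\,0\big)$. This proves (H2) with a deterministic functional $m$. By Step 2, it is positive on a suitable function of the conformal radius. Case (S) follows, and Theorem 1 is proved. ∎
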